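\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\XX}{\mathcal X}
\newcommand{\VV}{\mathcal V}
\newcommand{\RR}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Optimal bodies of small height in Newton's aerodynamical problem\\
and a sharp inequality between partial derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Newton's problem asks for a convex body of least resistance with a circular base and a given height $M$. Its solutions are not bodies of revolution, and their shape has so far been described only numerically. We solve the problem asymptotically as $M\to0$, with no assumption of symmetry or structure. Every optimal body is, up to $o(M^2)$, the convex hull of the base and of about $5\pi/(4\sqrt3\,M)$ almost equally spaced copies of an explicit plane curve. In particular, its top face is asymptotically an equilateral polygon. We also find the least resistance up to $o(M^4)$. The proof rests on a sharp inequality between $L_2$-norms of partial derivatives, whose extremal function is periodic and unique up to translation.
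\end{abstract}

\section{Introduction}

\subsection{Newton's problem with a circular base}

We determine the shape of the optimal bodies in Newton's problem when the base is a disc and the height tends to zero. The question reduces to a nonconvex variational problem on a strip, which amounts to an inequality between the two partial derivatives of a semiconcave function. We solve this limit problem exactly and then return to the optimal bodies. The setting is as follows.

\begin{quote}
Given the closed unit disc $\Omega\subset\R^2$ and $M>0$,
\begin{equation}\label{N}
\text{minimize}\qquad F(u)=\int_\Omega\frac{dx_1\,dx_2}{1+|\nabla u|^2}
\end{equation}
over upper semicontinuous concave functions $u:\Omega\to[0,M]$.
\end{quote}
Up to a factor, $F(u)$ is the drag of the body $C_u=\{(x_1,x_2,z):0\le z\le u(x_1,x_2)\}$ in a rarefied vertical flow of elastically reflected particles.

Newton found the best body of revolution. Buttazzo and Kawohl \cite{BK} posed the problem without symmetry. By \cite{BFK}, a solution exists, and every solution satisfies
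\begin{equation}\label{slope}
|\nabla u|\notin(0,1)\quad\text{almost everywhere.}
\end{equation}
These two facts are the only results on \eqref{N} that we use. It is also known that no solution is radial \cite{BrFK}, that solutions vanish on $\partial\Omega$ \cite{P1}, and that they are determined by their singular points \cite{P2}.

Explicit shapes have been obtained in narrower classes. Lachand-Robert and Peletier \cite{LP} showed that among convex hulls of the base and a top face, the best top face is a regular polygon. Lokutsievskiy and Zelikin \cite{LZ2} treated convex hulls of the base and one vertical plane curve. In the full class, the computations of Lachand-Robert and Oudet \cite{LO} and Wachsmuth \cite{W} show a polygonal top face with curved edges running from its vertices to the base. Wachsmuth conjectured that the optimal body is the convex hull of the base and equally spaced congruent meridian curves. Later, Lokutsievskiy, Wachsmuth and Zelikin \cite{LWZ} proved that the proposed bodies are not optimal when they contain certain conical parts, as happens for $M=0.9$ and $M=1$. To our knowledge, the computed picture has not been confirmed for actual solutions in any range of heights. We confirm it in the limit $M\to0$.

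The results are stated in Section \ref{s12} and proved in Sections \ref{s1a}--\ref{s2}.

\subsection{The limit problem and main results}\label{s12}

Put $B=5/4$. Let $\XX$ be the set of continuous functions $X(b,t)$ on $[0,B]\times\R$, periodic in $t$ with an arbitrary period, such that
\begin{itemize}
\item $X(0,t)=0$, and $X$ is concave, nondecreasing and uniformly Lipschitz in $b$;
\item $X+t^2/2$ is convex in $t$.
\end{itemize}
Here $b$ will be a rescaled height, $t$ a rescaled angle, and $X$ a correction to the support function of a horizontal section. For $X\in\XX$ put
$$
Z(b,x)=\min_t\Big[X(b,t)+\frac{(t-x)^2}2\Big],\qquad
\E(X)=\int_0^B\av{\tfrac32Z_b^2-\tfrac12Z_x^2-Z}_x db,
$$
where $\av{\cdot}_x$ is the mean over a period in $x$. Note that $Z-x^2/2$ is concave in $(b,x)$.

Let $k(b)=(b-1)_+^2/2$ and $D(b)=b/12-k(b)/3$. Define $X_*\in\XX$, of period 2, by
\begin{equation}\label{Xstar}
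X_*(b,t)=D(b)+\begin{cases}\bar b-(\bar b^2+t^2)/2,&|t|\le \bar b,\\ \bar b\,(1-|t|),&\bar b\le|t|\le1,\end{cases}
\qquad \bar b=\min(b,1).
\end{equation}

\begin{theorem}\label{t1}
(a) For every $X\in\XX$,
$$\E(X)\ge\E(X_*)=-\frac{205}{1152}=:e_0.$$

(b) Call $t_0$ a $(T,\epsilon)$-bad point of $X$ if no translate of $X_*$ in $t$ is uniformly within $\epsilon$ of $X$ on $[0,B]\times[t_0-T,t_0+T]$. For any $T,\epsilon>0$ there is $C$ such that, for every $X\in\XX$, the proportion of such points in a period is at most $C(\E(X)-e_0)$. Equality in (a) holds only for translates of $X_*$.
\end{theorem}

\begin{remark}
Claim (a) bounds the $L_2$-norm of $Z_x$ in terms of that of $Z_b$. Plakhov and Protasov \cite{PP} linked Newton's problem to inequalities of this kind when studying local minimality of the flat surface. The bound $q^2\le 2Y$ used below is a counterpart of their Lemma 1. The Legendre transform was applied to Newton's problem in \cite{LZ1,LZ2}, and the form of $X_*$ is suggested by the bodies of \cite{W}. The passage from mean energy to local patterns is in the spirit of \cite{AM}.
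\end{remark}

We now return to problem \eqref{N}. Let
$$
h(y)=\begin{cases}\frac{13}5y-\frac32y^2,&0\le y\le\frac45,\\[1mm] \frac{16}{25}+y-\frac12y^2,&\frac45\le y\le1,\end{cases}
\qquad r(z)=1-z+M^2h(z/M),
$$
and let $L_\theta$ be the curve $(r(z)\cos\theta,\,r(z)\sin\theta,\,z)$, $0\le z\le M$.

\begin{theorem}\label{t2}
For each $M$ let $u=u_M$ be any solution of \eqref{N}, and let $M\to0$.

(a) The least resistance is
$$
F(u)=\pi\Big(1-M+\frac12M^2-\frac{41}{150}M^3+\frac{17749}{37500}M^4+o(M^4)\Big).
$$

(b) There are angles $\theta_1<\dots<\theta_n<\theta_{n+1}=\theta_1+2\pi$, with
$$
\theta_{j+1}-\theta_j=\Big(\frac{8\sqrt3}5+o(1)\Big)M\quad\text{uniformly in }j,
$$
such that each horizontal section of $C_u$ is within Hausdorff distance $o(M^2)$, uniformly in the height, of the corresponding section of
$$\operatorname{conv}\big((\Omega\times\{0\})\cup L_{\theta_1}\cup\dots\cup L_{\theta_n}\big).$$
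\end{theorem}

\begin{cor}
The top face of every optimal body is within $o(M^2)$ of a polygon inscribed in the circle of radius $1-M+\frac{57}{50}M^2$. This polygon has $\big(\frac{5\pi}{4\sqrt3}+o(1)\big)M^{-1}$ sides, each of length $\big(\frac{8\sqrt3}5+o(1)\big)M$.
\end{cor}

\begin{remark}
The polygon deviates from its circumscribed circle by about $\frac{24}{25}M^2$, so the accuracy $o(M^2)$ resolves every side. For Newton's body of revolution the expansion in (a) has $1/6$ in place of $41/150$.
\end{remark}

Theorem \ref{t2} is an asymptotic statement. Whether the top face is exactly a regular polygon for a fixed small $M$ remains open.

\section{Proof of Theorem \ref{t1}: claim (a)}\label{s1a}

We pass to the variable $\tau$ dual to $b$ and estimate the energy separately for $\tau<1/6$ and $\tau>1/6$. The two estimates, based on Lemmas \ref{l2} and \ref{l3}, are joined by a functional $\Psi$ defined on functions of one variable.

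\medskip
\underline{Two means.}
Let $U(t)$ be periodic with $U''\ge-1$, and let $Y(x)=\min_t[U(t)+(t-x)^2/2]$. Then $x^2/2-Y$ is the Legendre transform of $U+t^2/2$. So the monotone maps $x=t+U'(t)$ and $t=x-Y'(x)$ are mutually inverse, and $dx$ corresponds to the measure $(1+U'')\,dt$. At corresponding points put
$$
V=U(t),\qquad q=x-t,\qquad\text{so that}\qquad Y=V+q^2/2 .
$$
A function $f$ of $V,Y,q$ has two means over a period: $\av f_t$, computed with $V=U(t)$, $q=U'(t)$, and $\av f_x$, computed with $Y=Y(x)$, $q=Y'(x)$. When $V\ge0$ we write
$$
a=\sqrt{2Y},\qquad p=\sqrt{2V},\qquad a^2=p^2+q^2 .
$$
If $U$ depends on a parameter, then $U$ and $Y$ have the same derivative in the parameter at corresponding points.

Let $P(V,Y)$ be continuous on $\{V\le Y\}$ and $C^1$ on each of the four closed parts cut out by the lines $V=0$ and $Y=1/2$. On these lines derivatives are taken from the sides $V\le0$ and $Y\ge1/2$. Put
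\begin{align*}
\varphi(V,q)&=P(V,V)-\int_0^q(q-r)\,P_Y(V,V+r^2/2)\,dr,\\
\psi(Y,q)&=P(Y,Y)+\int_0^q(q-r)\,P_V(Y-r^2/2,Y)\,dr .
\end{align*}
These functions are continuous. They are the only solutions of $\varphi-q\varphi_q=P$ and $\psi-q\psi_q=P$ that are even and $C^1$ in $q$. Where $P$ is smooth,
\begin{equation}\label{rel}
\begin{gathered}
\varphi_{qq}=-P_Y,\qquad \psi_{qq}=P_V,\\
\varphi_V-q\varphi_{qV}=\psi_Y-q\psi_{qY}=P_V+P_Y .
\end{gathered}
\end{equation}

\begin{lemma}\label{l1}
One has $\av\varphi_t=\av\psi_x$. Along a smooth family $U(\tau,t)$ of fixed period with $U_{tt}>-1$, this quantity is absolutely continuous in $\tau$, with derivative $\av{P_VU_\tau}_t+\av{P_YU_\tau}_x$.
\end{lemma}

\begin{proof}
Let $P$ be smooth. Integrating by parts and using \eqref{rel}, we find that the derivatives of the two means are
$$
\av{U_\tau\big(P_V+P_Y(1+U_{tt})\big)}_t\quad\text{and}\quad\av{Y_\tau\big(P_Y+P_V(1-Y_{xx})\big)}_x .
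$$
Both equal the stated expression. The family $\tau U$, $0\le\tau\le1$, then gives $\av\varphi_t=\av\psi_x$ for smooth $U$ with $U''>-1$. For general $P$, mollify using only values at smaller $V$ and larger $Y$; the derivatives converge boundedly at every point. General $U$ are treated by approximation.
\end{proof}

The choices $P=V$ and $P=Y-V$ give
\begin{equation}\label{means}
\av V_t=\av{Y+q^2/2}_x,\qquad\av{q^2}_t=\av{q^2}_x .
\end{equation}
Apply this to $U=X(b,\cdot)$, and write $s$ for $X_b=Z_b$. Then
\begin{equation}\label{E}
\E(X)=\int_0^B\Big(\tfrac32\av{s^2}_x-\av X_t\Big)db .
\end{equation}

We evaluate \eqref{E} for $X_*$ on the half-period $0\le t\le1$. For $b\le1$, the measure $dx$ corresponds to Lebesgue measure on $[b,1]$ plus the mass $b$ at $t=1$. On its support $s=\frac{13}{12}-t$, and $\av{X_*}_t=D+b/2-b^3/6$. For $b\ge1$ it corresponds to the unit mass at $t=1$, with $s=D'$ and $\av{X_*}_t=D+1/3$. Hence
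$$
\int_0^B\av{s^2}_xdb=\frac{205}{1728},\qquad\int_0^B\av{X_*}_tdb=\frac{205}{576},\qquad\E(X_*)=e_0 .
$$

\medskip
\underline{The functional $\Psi$.}
From now on $c=4/\pi$ and
$$
P=\begin{cases}(a^3-1)V+\frac c3(1-a^2)p^3,&V\ge0,\ a\le1,\\ (a-1)V,&V\ge0,\ a\ge1,\\ -V\,(\frac12-Y)_+,&V\le0 .\end{cases}
$$
Put $\Psi(U)=\av\varphi_t=\av\psi_x$, $\gamma=P_V$ and $\eta=P_Y$. With our convention, $\gamma^2$ and $\eta^2$ are lower semicontinuous. For $V>0$, $a<1$,
\begin{equation}\label{ge}
\begin{gathered}
-\gamma=(1-a)\big[1+a+a^2-c(1+a)p\big]>0,\\
0<\eta=V\big(3a-\tfrac{4c}3p\big)\le V\big(3a-\tfrac53p\big).
\end{gathered}
\end{equation}

Let $\omega(\zeta)$ be the even function on $[-1,1]$ with $\omega(1)=0$ and $\omega''=1-cr$, where $r=\sqrt{1-\zeta^2}$. By the choice of $c$ we have $\omega'(1)=0$. Differentiation then confirms the identity
\begin{equation}\label{om}
\omega-\zeta\omega'=r^2/2-cr^3/3 .
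\end{equation}
It follows that for $V\ge0$
\begin{equation}\label{psi}
\psi=\tfrac12(a-1)(a^2+q^2)-(1-a^2)_+\,a^3\omega(q/a).
\end{equation}

If $f(1)=0$ and $f-\zeta f'\ge0$ on $(0,1)$, then $f/\zeta$ is nonincreasing, and so $f\ge0$. This applies to $f=\omega$. It also applies to $f=r^4/8-r^6/32-\omega$, for which
$$f-\zeta f'=r^3\big(\tfrac c3-\tfrac9{16}r+\tfrac5{32}r^3\big)\ge r^3\big(\tfrac c3-\tfrac{13}{32}\big)\ge0.$$
Thus
\begin{equation}\label{omb}
0\le a^3\omega(q/a)\le\frac{V^2}{2a}\Big(1-\frac V{2a^2}\Big).
\end{equation}

\begin{lemma}\label{l2}
If $U$ is smooth and periodic, $U''>-1$ and $U\ge-3/16$, then
$$
4\Psi(U)+\tfrac12\av{1-q^2}_t\ \ge\ \tfrac13\av{\gamma^2}_t+\tfrac13\av{\eta^2}_x .
$$
\end{lemma}

\begin{proof}
By a \emph{path} we mean a curve in the $(V,Y)$-plane along which both coordinates are nondecreasing, which has its ends on the line $V=Y$ and otherwise lies in $V<Y$. On it we put $q=\sqrt{2(Y-V)}$, $dt=dV/q$, $dx=dY/q$, and we require $\int dt<\infty$. Note that $dx-dt=dq$. Each component of $\{U'\ne0\}$ gives a path. Conversely, a path describes a half-period of an even periodic function with second derivative $\ge-1$. By Lemma \ref{l1} and \eqref{means}, its contribution to the difference of the two sides can therefore be written in either of the forms
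\begin{align}
S&=\int\Big(4\varphi+\frac{1-q^2}2-\frac{\gamma^2}3\Big)dt-\int\frac{\eta^2}3\,dx\label{St}\\
&=\int\Big(4\psi+\frac{1-q^2}2-\frac{\eta^2}3\Big)dx-\int\frac{\gamma^2}3\,dt.\label{Sx}
\end{align}
We show that $S\ge0$. Let the path start at $(v,v)$. Let $R^2/2$ be the positive part of the final value of $Y$, with $R\ge0$.

\smallskip
\emph{Step 1: paths made of two segments.} Let $v\ge0$ and $R\le1$, and let the path follow the line $V=v$ and then the line $Y=R^2/2$. Put $\ell=\sqrt{R^2-2v}$. In \eqref{Sx} the first integral is taken over the first segment and the second over the second, each with respect to $q\in[0,\ell]$.

On the first segment $a^2=2v+q^2$, and \eqref{psi}, \eqref{omb} give
$$
\psi\ge\Big(a^3-va-\frac{v^2}{2a}\Big)+\frac{v^2}2\Big(a-\frac va\Big)+\frac{v^3}{4a^3}-v-q^2 .
$$
The first three terms are the $q$-derivatives of $qa(a^2+v)/4$, $v^2qa/4$ and $v^2q/(8a)$. Hence
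$$
\int_0^\ell\Big(4\psi+\frac{1-q^2}2\Big)dq\ge\ell\Big[(1-R)^2\big(R+\tfrac12\big)-v(1-R)+v^2\Big(R+\frac1{2R}\Big)\Big].
$$
By \eqref{ge}, $\eta^2\le v^2(9a^2-7p^2)=v^2(9q^2+4v)$. So $\frac13\int_0^\ell\eta^2dq\le\ell v^2R$.

On the second segment $p=\sqrt{R^2-q^2}$, and $\gamma^2$ is nondecreasing in $q$. Its mean over $[0,\ell]$ is thus at most its mean over $[0,R]$. On $[0,R]$ the function $cp$ has mean $R$ and variance $(\frac23c^2-1)R^2<\frac18$. By \eqref{ge}, the mean of $\gamma^2$ is at most $\frac32(1-R)^2$. Altogether,
$$
S\ge\ell\Big[R(1-R)^2-v(1-R)+\frac{v^2}{2R}\Big]\ge0 .
$$

\emph{Step 2: all paths with $v\ge0$, $R\le1$.} Put $A(Y,q)=\int_0^q\gamma^2(Y-r^2/2,Y)\,dr$. Then $\gamma^2dt=(\gamma^2+qA_Y)\,dx-dA$, and $A$ vanishes at both ends of the path. Thus $S=\int G(Y,q)\,dY/q$, where
$$G=4\psi+\tfrac12(1-q^2)-\tfrac13(\eta^2+\gamma^2+qA_Y).$$
Since $q\le\sqrt{2(Y-v)}$ on the path, Step 1 gives $S\ge0$ provided that $G/q$ is nonincreasing in $q$. Put $\Gamma=-\gamma$ and $n=P_{VY}=3a-2cp\ge0$. We have to prove that
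$$
\Pi:=G-qG_q=4P+\frac{1+q^2}2-\frac{\Gamma^2+\eta^2}3-\frac23q^2n(\Gamma+\eta)\ge0 .
$$

Fix $a$ and put $y=p^2/a^2\in[0,1]$. Let $\Gamma_0=1-a^3$ be the value of $\Gamma$ at $p=0$, and let $\Gamma_1$, $P_1$ be the values of $\Gamma$, $P$ at $p=a$. We have
$$
4P=4yP_1-\tfrac{4c}3(1-a^2)p^2(a-p)\ge4yP_1-\tfrac{4c}3pq^2\Gamma_0,
$$
$$
\tfrac23q^2n\Gamma\le\tfrac23q^2n\Gamma_0=2(1-y)a^3\Gamma_0-\tfrac{4c}3pq^2\Gamma_0 .
$$
The function $\Gamma^2$ is convex in $y$, so $\Gamma^2\le y\Gamma_1^2+(1-y)\Gamma_0^2$. Maximizing quadratic polynomials in $p$ gives $\eta\le\frac23a^2p$ and $pn\le a^2$. Hence $\frac13\eta^2\le\frac16a^6y$ and $\frac23q^2n\eta\le\frac12a^6(1-y)$. Therefore
$$
\Pi\ge y\Big[\frac12+4P_1-\frac{\Gamma_1^2}3-\frac{a^6}6\Big]+(1-y)\Big[\frac{1+a^2}2-\frac{\Gamma_0^2}3-2a^3\Gamma_0-\frac{a^6}2\Big].
$$
Since $4P_1\ge-2a^2+\frac53a^3+\frac13a^5$ and $0\le\Gamma_1\le1-a$, the first bracket is at least
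$$\tfrac16-\tfrac a3(1-a)(5a-2)\ge\tfrac16-\tfrac3{20}>0.$$
The second equals $\frac16+\frac12a^2-\frac43a^3+\frac76a^6\ge\frac16(1-5a^3+7a^6)>0$.

\smallskip
\emph{Step 3: paths with $v\ge0$, $R>1$.} On the part where $a>1$ we have $\gamma=a-1$ and $\eta=V/a$. Integration of $d(q(a-1)^2)$ over this part gives $\int\gamma^2dt=\int\big((a-1)^2+2(a-1)q^2/a\big)dx$. So this part contributes $\int G\,dx$ to \eqref{Sx}, where now
\begin{align*}
G&=2(a-1)(a^2+q^2)+V-\frac{a^2-1}2-\frac{V^2}{3a^2}-\frac{(a-1)^2}3-\frac{2(a-1)q^2}{3a}\\
&\ge(a-1)\Big(2a^2-\frac{a+1}2-\frac{a-1}3\Big)\ge a-1 .
\end{align*}
Complete the rest of the path, if there is any, by a segment of the line $Y=1/2$. This segment contributes nothing to \eqref{Sx}, and Step 2 applies to the new path. Hence $S\ge0$. If $v=0$, then $dx\ge da$ gives the stronger bound $S\ge(R-1)^2/2$.

\smallskip
\emph{Step 4: paths with $-3/16\le v<0$.} Put $\delta=(R-1)_+$. If the path reaches $V>0$, replace its part in $V\le0$ by a segment of the line $V=0$ starting at the origin. Such a segment contributes nothing to \eqref{St}. By Steps 2 and 3, the part in $V>0$ contributes at least $\delta^2/2$ to \eqref{St}.

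For $V<0$ put $q_0=\sqrt{1+2|V|}<6/5$. Then $\varphi=|V|(q_0^2+q^2)/2$ for $q\le q_0$, and $\varphi=|V|q_0q$ for $q\ge q_0$. Hence $\varphi\ge|V|q$ and $V^2\le\frac38\varphi$. Also,
$$
\gamma^2\le2V^2+\tfrac12(1-q^2)_+^2,\qquad \tfrac12(1-q^2)-\tfrac16(1-q^2)_+^2\ge-q\,(q-1)_+,
$$
and $(q-1)_+\le\delta+|V|$. On the initial arc where $V<0$ and $Y<1/2$ we have $\eta^2dx=V^2(dt+dq)$ and $q<6/5$. Integration by parts gives $\int V^2dq\le\frac65v^2$ there. On the rest of the part in $V<0$ we have $\eta=0$. So the part in $V<0$ contributes at least
$$
\int_v^0\Big(\frac{29}8|V|-\delta-|V|\Big)dV-\frac25v^2\ge\frac{v^2}2-|v|\delta\ge-\frac{\delta^2}2 .
$$
Again $S\ge0$.

\smallskip
It remains to consider the set $\{U'=0\}$. There $dx=dt$ almost everywhere, and the integrand is $4P+\frac12-\frac13(\gamma^2+\eta^2)$. For $0<V<1/2$ this is the value of $\Pi$ at $q=0$, and for $V\ge1/2$ it is the value of $G$ from Step 3 at $q=0$. For $V\le0$ it is positive, because $P\ge0$, $|\gamma|\le11/16$ and $|\eta|\le3/16$.
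\end{proof}

\underline{A null Lagrangian.}
Let $\VV$ be the set of continuous functions $V(\tau,t)\ge0$ on $[0,\infty)\times\R$ such that $V+t^2/2$ is convex and $-B\le V_\tau\le0$. We use the above notation for $U=V(\tau,\cdot)$ and put $b=-V_\tau=-Y_\tau$. The function $Y(\tau,x)$ is convex in $\tau$, and $Y_{xx}\le1$. Call $V\in\VV$ \emph{regular} if it is smooth, is periodic in $t$, vanishes for large $\tau$ and has $V_{tt}>-1$.

\begin{lemma}\label{l3}
For regular $V$ and $\tau_0\ge0$,
\begin{multline*}
\int_{\tau_0}^\infty\Big(\tfrac12\av{b^2}_t+3\av Y_x\Big)d\tau\ \ge\ \Psi(V(\tau_0,\cdot))+\av{V(\tau_0,\cdot)}_t\\
+\int_{\tau_0}^\infty\Big(\tfrac17\av{(a-b)^2}_t+\tfrac16\av{V\min(a,1)}_x\Big)d\tau .
\end{multline*}
\end{lemma}

\begin{proof}
Let $\lambda=b/a$. Put $m(\lambda)=0$ for $\lambda\le1$ and $m(\lambda)=(\lambda-1)^2/\lambda$ for $\lambda\ge1$. For $b\le1$ define
$$
\Theta(Y,b,q)=\tfrac14a^2q^2-\tfrac12ab(a^2+q^2)+m(\lambda)\,a^4\omega(q/a),
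$$
and continue $\Theta$ to $b>1$ by its tangent line in $b$. Then $\Theta$ is convex in $b$, and by \eqref{psi}
\begin{equation}\label{Tb}
-\Theta_b\ge-\Theta_b|_{b=1}=\psi+Y+q^2/2 .
\end{equation}
As functions of $(\tau,x)$, both $\Theta_b$ and $\Theta_q$ are continuous and vanish on $\{Y=0\}$. On $\{Y>0\}$ they are locally Lipschitz with bounded gradient. So they are Lipschitz. By the chain rule, almost everywhere on $\{Y>0\}$,
\begin{equation}\label{null}
\tfrac12b^2(1-Y_{xx})+3Y-\partial_\tau\Theta_b-\partial_x\Theta_q=\alpha\,(1-Y_{xx})+\Theta_{bb}Y_{\tau\tau}+\sigma,
\end{equation}
where
$$
\alpha=\tfrac12b^2+\Theta_{qq},\qquad\sigma=3Y+b\Theta_{bY}-q\Theta_{qY}-\Theta_{qq}.
$$
On $\{Y=0\}$ we have $a=b=V=0$, and the left side of \eqref{null} vanishes almost everywhere.

For $b\le1$, direct computation using \eqref{om} gives
$$
\alpha=\tfrac12(a-b)^2+ma^2\omega'',\qquad
\sigma=V(2-\lambda+m)+(3\lambda m'-3m-\lambda^2m'')\,a^2\omega .
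$$
Since $ma^2\le(a-b)^2$ and $\omega''\ge1-c$, we get $\alpha\ge(a-b)^2/5$. If $\lambda\le1$, then $\sigma\ge V$. If $\lambda>1$, then by \eqref{omb}
\begin{equation}\label{sig}
\sigma=\frac V\lambda+\Big(6-\frac8\lambda\Big)a^2\omega\ge\frac{V-2a^2\omega}\lambda\ge V\Big(a-\frac p2\Big).
\end{equation}

Now let $1<b\le5/4$. If $a\ge1$, then $\alpha=(a-b)^2/2$ and $\sigma=V(2-b/a)\ge3V/4$. If $a<1$, then \eqref{rel}, \eqref{ge} and \eqref{sig} give
\begin{align*}
\alpha&=\alpha|_{b=1}+\tfrac12(b-1)^2-(b-1)\gamma\ge\tfrac15(1-a)^2+\tfrac12(b-1)^2\ge\tfrac17(a-b)^2,\\
\sigma&=\sigma|_{b=1}-(b-1)\eta\ge V\big(a-\tfrac p2\big)-\tfrac14V\big(3a-\tfrac53p\big)\ge\tfrac16aV .
\end{align*}
So in all cases $\alpha\ge(a-b)^2/7$ and $\sigma\ge V\min(a,1)/6$. It remains to integrate \eqref{null}, using $(1-Y_{xx})\,dx=dt$, $\Theta_{bb}Y_{\tau\tau}\ge0$, \eqref{Tb} and \eqref{means}.
\end{proof}

\underline{Conclusion of the proof.}
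Given $X\in\XX$, define its \emph{transform}
\begin{equation}\label{tr}
V(\tau,t)=\max_{0\le b\le B}\big[X(b,t)+D(b)-b\tau\big].
\end{equation}
It belongs to $\VV$ and vanishes for large $\tau$. By the minimax theorem, $Y(\tau,x)=\max_b[Z+D-b\tau]$.

Let $f$ be concave, nondecreasing and Lipschitz on $[0,B]$, with $f(0)=0$. Put $f^*(\tau)=\max_b(f-b\tau)$. The monotone functions $f'(b)$ and $b(\tau)=-(f^*)'(\tau)$ are mutually inverse. By Fubini's theorem,
$$
\int_0^Bf\,db=Bf^*(0)-\int_0^\infty\frac{b^2}2d\tau,\qquad\int_0^B\frac{f'^2}2db=\int_0^\infty f^*d\tau,
$$
$$
\int_0^BD'f'\,db=\int_0^\infty D(b)\,d\tau=\frac{f^*(0)}{12}-\frac13\int_0^\infty k(b)\,d\tau .
$$
Apply the first identity to $X+D$ and the other two to $Z+D$. Since $\int_0^B(\frac32D'^2+D)\,db=\frac{87}{1152}$, formula \eqref{E} becomes
\begin{multline}\label{dual}
\E=\frac{87}{1152}-\frac54\av{V(0,\cdot)}_t-\frac14\av{Y(0,\cdot)}_x\\
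+\int_0^\infty\Big(\tfrac12\av{b^2}_t+\av{3Y+k(b)}_x\Big)d\tau .
\end{multline}

We first estimate the right side of \eqref{dual} for regular $V$. For $0\le\tau\le1/6$ put
$$
\beta=\tfrac54-\tfrac32\tau,\qquad v(\tau)=\tfrac13(\beta^2-1),\qquad U=V-v(\tau),\qquad\xi=b-\beta=-U_\tau .
$$
For these $\tau$, the quantities $\gamma$ and $\eta$ refer to $U$; that is, they are evaluated at $(V-v,Y-v)$. Note that $v\le\min(\frac3{16},\beta-1)$.

Expand $b^2/2$ and $k(b)$ about $\beta$, integrate the terms linear in $\xi$ by parts in $\tau$, and use \eqref{means}. The constant terms add up to
$$\frac{87}{1152}-\frac32v(0)+\int_0^{1/6}\Big(\frac{\beta^2}2+k(\beta)+3v\Big)d\tau=-\frac{61}{1152},$$
and we obtain
\begin{align}
\E={}&-\frac{61}{1152}+\int_0^{1/6}\Big(\tfrac12\av{\xi^2}_t+\av{k(b)-k(\beta)-(\beta-1)\xi}_x-\tfrac34\av{q^2}_t\Big)d\tau\notag\\
&-\av{V(\tfrac16,\cdot)}_t+\int_{1/6}^\infty\Big(\tfrac12\av{b^2}_t+\av{3Y+k(b)}_x\Big)d\tau .\label{split}
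\end{align}
In the second line we drop $k\ge0$ and apply Lemma \ref{l3}. This produces the term $\Psi(U(\frac16,\cdot))$. By Lemma \ref{l1},
$$
\Psi(U(\tfrac16,\cdot))=\int_0^{1/6}\frac d{d\tau}\big(6\tau\Psi(U)\big)d\tau=\int_0^{1/6}\Big(6\Psi(U)-6\tau\av{\gamma\xi}_t-6\tau\av{\eta\xi}_x\Big)d\tau .
$$
We have $\frac12\xi^2-6\tau\gamma\xi\ge-18\tau^2\gamma^2$. Further, $k(b)\ge y(b-1)-y^2/2$ for all $y\ge0$. Since $\eta\ge-v$, we may take $y=\beta-1+6\tau\eta$, which gives
$$
k(b)-k(\beta)-(\beta-1)\xi-6\tau\eta\xi\ge-18\tau^2\eta^2 .
$$
Finally, Lemma \ref{l2} gives $6\Psi(U)-\frac34\av{q^2}_t\ge-\frac34+\frac12\av{\gamma^2}_t+\frac12\av{\eta^2}_x$. Substitute these bounds into \eqref{split}. As $-\frac{61}{1152}-\frac18=e_0$, the result is
\begin{equation}\label{main}
\E\ge e_0+\int_0^\infty\big(\av{f_1}_t+\av{f_2}_x\big)d\tau,
\end{equation}
where
$$
(f_1,f_2)=\begin{cases}\frac12(1-36\tau^2)\,(\gamma^2,\ \eta^2),&\tau<1/6,\\[1mm] \big(\frac17(a-b)^2,\ \frac16V\min(a,1)\big),&\tau>1/6 .\end{cases}
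$$

A general transform $V$ is a uniform limit of regular functions: shift it in $\tau$, mollify, and multiply by a factor slightly less than 1. By convexity, the first derivatives of $V$ and $Y$ converge boundedly almost everywhere. So \eqref{dual} passes to the limit. Since $f_1$ and $f_2$ are nonnegative and lower semicontinuous, \eqref{main} persists by Fatou's lemma. Claim (a) is proved.

\section{Proof of Theorem \ref{t1}: claim (b)}\label{s1b}

For $V\in\VV$, not necessarily periodic, and an interval $J$, define the \emph{defect}
$$
\RR_V(J)=\int_0^\infty\Big(\int_Jf_1\,dt+\int_Jf_2\,dx\Big)d\tau .
$$
By \eqref{main}, the transform $V_*$ of $X_*$ has zero defect on $\R$.

\medskip
\underline{Functions of zero defect.} Let $\RR_V(\R)=0$. For almost every $\tau<1/6$ we have $\eta=0$ for almost all $x$ and $\gamma=0$ for almost all $t$. Since $\eta\ne0$ wherever $Y-v<0$, we get $Y\ge v$, and hence $U=V-v\ge0$. Since $\eta>0$ wherever $U>0$, the measure $1+U_{tt}$ vanishes on $\{U>0\}$. So on each component of this set $U$ is an arch $(R^2-(t-t_0)^2)/2$. The condition $\gamma=0$ forces $R=1$, and it forces $\{U=0\}$ to have measure zero. Thus $U(\tau,\cdot)$ is a row of adjacent arches of width 2. By continuity this holds for all $\tau\le1/6$.

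Put $U=V$ for $\tau\ge1/6$, and let $W=V+t^2/2$. Since $f_2=0$, we have $W_{tt}=0$ in the whole open set $\{U>0,\ \tau>0\}$. The Hessian of $W$ is a nonnegative matrix measure, so $W_{\tau t}=0$ there too. Hence $W_t$, which is the centre of the arch, is locally constant. For $\tau\le1/6$ the centres therefore do not move, and we may assume that they are the even integers.

Since $V$ is nonincreasing in $\tau$, each point with $\tau>1/6$ and $V>0$ is joined to the line $\tau=1/6$ by a segment $t=\mathrm{const}$ on which $V>0$. Consequently $V=(a(\tau)^2-t^2)_+/2$ for $|t|\le1$, $\tau\ge1/6$. The condition $b=a$ now gives $a(\tau)=(7/6-\tau)_+$.

So $V$ is unique up to translation, and it is a translate of $V_*$. The inverse of \eqref{tr} is
\begin{equation}\label{inv}
X(b,t)=\inf_{\tau\ge0}\big[V(\tau,t)+b\tau\big]-D(b).
\end{equation}
This settles the case of equality.

\medskip
\underline{Compactness.} Let $V_j\in\VV$ and $\RR_{V_j}([-j,j])\to0$. Since $\gamma\ge\sqrt{2U}-1$ when $U\ge1/2$, the $V_j$ are bounded in $L_1([0,\frac1{12}]\times[-T,T])$ for every $T$. By convexity and the bounds on $V_\tau$, they are locally bounded and equicontinuous. So a subsequence converges locally uniformly to some $V\in\VV$.

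As $V_j\ge0$, the minima defining $Y_j$ are attained at locally bounded distances. Hence the $Y_j$ converge locally uniformly too, and all first derivatives converge almost everywhere. By Fatou's lemma $V$ has zero defect, so it is a translate of $V_*$. The $V_j$ are nonincreasing in $\tau$, and $V_*=0$ for $\tau\ge7/6$. The convergence is therefore uniform on every set $[0,\infty)\times[-T,T]$.

Together with \eqref{inv}, this shows that for any $T,\epsilon$ there are $T',\delta>0$ such that
$$\RR_V([t_0-T',t_0+T'])\ge\delta$$
at every $(T,\epsilon)$-bad point $t_0$ of any $X\in\XX$ with transform $V$. By \eqref{main}, the mean of the left side over $t_0$ is at most $2T'(\E(X)-e_0)$. Claim (b) follows with $C=2T'/\delta$.

\section{Proof of Theorem \ref{t2}}\label{s2}

\underline{A formula for the resistance.}
Let $u$ be admissible in \eqref{N}, with $\max u=M<1$. Let $H(z,\theta)$ be the support function of the section $K_z=\{u\ge z\}$. It is concave in $z$, and $H(0,\theta)=1$. Put $\rho=-H_z\ge0$, taking the left derivative.

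Consider a point of $\partial K_z$, $0<z<M$, with outer normal $(\cos\theta,\sin\theta)$. If it is an interior point of $\Omega$ where $u$ is differentiable, then $|\nabla u|=1/\rho$. If it lies on $\partial\Omega$, then $\rho=0$. Arc length on $\partial K_z$ corresponds to the measure $(H+H_{\theta\theta})\,d\theta$. So the coarea formula gives
$$
\pi-F(u)=\int_0^M\!\!\int_0^{2\pi}\frac\rho{1+\rho^2}\,(H+H_{\theta\theta})\,d\theta\,dz .
$$

Take $\kappa>0$, put $\ve=\sqrt3\,\kappa$, and define $X$ by
\begin{equation}\label{HX}
H(z,\theta)=(1-z)\big(1+\ve^2X(b,t)\big),\qquad z=\frac{\kappa b}{1+\kappa b},\qquad\theta=\ve t .
\end{equation}
Here $0\le b\le b_M=M/(\kappa(1-M))$. The map $(z,H)\mapsto(b,X)$ is projective, so $X$ is concave in $b$. Also $X(0,t)=0$. Put
$$
s=X_b,\qquad N=X-bs\ge0,\qquad w=s-\kappa N,\qquad\nu=(1+\ve^2X+X_{tt})\,dt\ge0 .
$$
Then $\rho=1-3\kappa w$. Since $\frac\rho{1+\rho^2}=\frac12-\frac{(1-\rho)^2}{2(1+\rho^2)}$, we get the exact formula
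\begin{equation}\label{F}
\begin{gathered}
F(u)=\pi\big(1-M+\tfrac12M^2\big)+3\pi\kappa^3\E_\kappa,\\
\E_\kappa=\int_0^{b_M}\Big(\av{\frac{3w^2}{1+\rho^2}}_\nu-\av X_t\Big)\frac{db}{(1+\kappa b)^3}.
\end{gathered}
\end{equation}
Here $\av\cdot_\nu$ is the $\nu$-integral over a period, divided by the length of the period.

The formal expansion of $\E_\kappa$ in $\kappa$ starts with $\E$. The coefficient of $\kappa$ is
\begin{equation}\label{E1}
\int_0^B\Big(\av{\tfrac92s^2(s-b)-3sN}_x+3b\av X_t\Big)db .
\end{equation}
Denote its value at $X_*$ by $e_1$. We use the data listed after \eqref{E}. On the support of $dx$ we have $N=0$ for $b\le1$ and $N=(b^2-1)/6$ for $b\ge1$. Hence
$$
\int_0^B\av{s^2(s-b)}_xdb=\frac{17}{360},\qquad\int_0^B\av{sN}_xdb=\frac{17}{55296},
$$
$$
\int_0^Bb\av{X_*}_tdb=\frac{8611}{30720},\qquad e_1=\frac{48499}{46080}.
$$

\underline{The upper bound.}
Let $\kappa_0=\frac{4M}{5(1-M)}$, and let $n$ be an integer nearest to $\pi/(\sqrt3\kappa_0)$. For this construction only, choose $\ve=\sqrt3\kappa$ so that $1+\ve^2/2=1/\cos(\pi/n)$. Then $b_M=B+O(M)$. We use formula \eqref{Xstar} also for $b$ slightly greater than $B$.

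Take the convex hull of the base and of $n$ equally spaced meridian curves whose distance from the axis is $(1-z)(1+\ve^2X_*(b,0))$. For small $M$ this is the body of an admissible function. From \eqref{Xstar} one sees the following.
\begin{itemize}
\item[$(*)$] For $|y|\le1$, the function $X_*(\cdot,y)$ is the least concave majorant of $X_*(\cdot,0)-y^2/2$ that is nonnegative at $b=0$.
\end{itemize}
So for this body and $|\theta|\le\pi/n$,
$$
X(b,t)=\cos\theta\;X_*(b,y),\qquad\text{where}\quad1+\ve^2y^2/2=1/\cos\theta,\quad y\theta\ge0 .
$$
The variable $y$ runs over $[-1,1]$, and $y-t=O(\ve^2)$ together with its first two derivatives in $t$. Hence $X$, $s$, $N$ and $\nu$, expressed in $y$, differ from the corresponding data of $X_*$ by $O(\ve^2)$; for $\nu$ this holds in total variation. Denoting by $e(b)$ the integrand of \eqref{E} for $X_*$, we get
$$
\kappa^3\E_\kappa=\kappa^3\int_0^{b_M}e(b)\,db+\kappa^4e_1+O(M^5).
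$$
Here $\kappa=\kappa_0B/b_M$. Since $Be(B)=-\frac54\cdot\frac{41}{96}=3e_0$, the derivative of $b^{-3}\int_0^be$ vanishes at $b=B$. The right side therefore equals $\kappa_0^3(e_0+\kappa_0e_1)+O(M^5)$.

From now on $u$ is a solution of \eqref{N} and $\kappa=\kappa_0$, so that $b_M=B$. We have $\max u=M$, since $u$ is not constant and multiplying it by a factor greater than 1 decreases $F$. Comparison with the body just constructed gives
\begin{equation}\label{up}
\E_\kappa\le e_0+\kappa e_1+O(\kappa^2).
\end{equation}

\underline{The lower bound.}
The function $u$ is the infimum of its tangent planes at the points where \eqref{slope} holds. So $K_z$ is the intersection of $\Omega$ with half-planes
$$x_1\cos\theta+x_2\sin\theta\le d-\rho z,$$
where the triples $(\theta,d,\rho)$ do not depend on $z$ and satisfy $\rho\le1\le d$. Hence $K_z/(1-z)$ increases with $z$; that is, $X$ is nondecreasing in $b$. From $H\le1$ we get $\ve^2X\le\kappa b$. Thus $X$ is Lipschitz in $b$, and $\delta:=\ve^2\max X\le B\kappa$. It follows that
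$$
\bar X=\frac X{1+\delta}\in\XX,\qquad\nu\ge(1+\bar X_{tt})\,dt-\delta\,dt .
$$

Below, $Z$, $s$, $N$, $w$ refer to $\bar X$, and $C$ denotes absolute constants. Put $I=\int_0^B\av{s^2}_xdb$. We have
\begin{equation}\label{apr}
0\le N\le Z,\qquad Z_x^2\le2Z,\qquad Z^2\le B\int_0^BZ_b^2\,db,\qquad\int_0^B\av{s^2}_tdb\le2I .
\end{equation}
For the last inequality, apply \eqref{tr} to $\bar X$ without the term $D$. The left side becomes $2\int\av V_td\tau$, while $I=2\int\av Y_xd\tau$. By \eqref{means}, $\av V_t\le2\av Y_x$.

For $\rho\ge0$ one has $2/(1+\rho^2)\ge2-\rho$. So the expression averaged against $\nu$ in \eqref{F} is at least
$$
f=\tfrac32w_+^2(1+3\kappa\hat w),\qquad\hat w=\min(w_+,2).
$$
We have $0\le f\le Cs^2$, so $\av f_\nu\ge\av f_x-C\delta\av{s^2}_t$. Using $w_+^2\ge s^2-2\kappa sN$ and \eqref{apr}, we obtain
\begin{equation}\label{low}
\E_\kappa\ge\E(\bar X)+\kappa J-C(\kappa^2+\delta)(1+I),
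\end{equation}
where
$$
J=\int_0^B\Big(\av{\tfrac92s^2(\hat w-b)-3sN}_x+3b\av{\bar X}_t\Big)db,\qquad|J|\le C(1+I).
$$
Since $\E(\bar X)\ge\frac32I-C\sqrt I$, inequalities \eqref{up} and \eqref{low} give $I\le C$. With Theorem \ref{t1}(a), they also give $\E(\bar X)\to e_0$.

We now improve the bound on $\delta$. Let $\mu=\max\bar X=\bar X(B,t_0)$. Then $\bar X(B,t)\ge\mu/2$ for $|t-t_0|\le\sqrt\mu$. On the other hand, $\av{\bar X(B,\cdot)^2}_t\le2BI$ by \eqref{apr}, and the period is $2\pi/\ve$. Hence $\mu^{5/2}\le C/\kappa$, and $\delta=O(\kappa^{8/5})$.

Next we show that $J\to e_1$. Choose $(b,x)$ uniformly at random, with $x$ in a period. By Theorem \ref{t1}(b), the proportion of windows of any fixed length on which $\bar X$ is not close to a translate of $X_*$ tends to zero. Locally uniform convergence of $\bar X$ implies that of $Z$, and hence convergence of $\nabla Z$ almost everywhere. So the vector $(b,Z,Z_b,Z_x)$ converges in distribution to the corresponding vector for $X_*$.

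By \eqref{apr}, $Z$ and $Z_x^2$ are bounded in $L_2$, so their means converge. As $\E(\bar X)\to e_0$, the mean of $Z_b^2$ also converges to that of the limit. Hence $s^2=Z_b^2$ is uniformly integrable. So is $sN$, because $N=Z-Z_x^2/2-bs$ is bounded in $L_2$. Finally, $\av{\bar X}_t=\av{Z+Z_x^2/2}_x$, and $s\le13/12<2$ for $X_*$. Thus $J$ tends to the value of \eqref{E1} at $X_*$, which is $e_1$.

Now \eqref{up}, \eqref{low} and Theorem \ref{t1}(a) yield
\begin{equation}\label{fin}
\E_\kappa=e_0+\kappa e_1+o(\kappa),\qquad\E(\bar X)-e_0=o(\kappa).
\end{equation}

\underline{Proof of claim (a).}
Substitute \eqref{fin} and $\kappa=\frac45M/(1-M)$ into \eqref{F}. We have
$$
3\kappa^3e_0=-\frac{41}{150}(M^3+3M^4)+O(M^5),\qquad3\kappa^4e_1=\frac{48499}{37500}M^4+O(M^5),
$$
and the stated expansion follows.

\medskip
\underline{Proof of claim (b).}
Fix $T$ and $\epsilon$. If $t_0$ is a $(T,\epsilon)$-bad point of $\bar X$, then all points of $[t_0-1,t_0+1]$ are $(T+1,\epsilon)$-bad. They make up the proportion $\ve/\pi$ of the period. For small $M$ this contradicts Theorem \ref{t1}(b) and \eqref{fin}. So there are no bad points at all.

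Consequently, there are numbers $\epsilon_M\to0$ such that every closed interval of length 2 contains a point $t_0$ with
$$
|X(b,t_0+t)-X_*(b,t)|\le\epsilon_M\qquad\text{for }0\le b\le B,\ |t|\le10 .
$$
Two such points at distance at most 5 differ by an even integer, up to $o(1)$. Choose, modulo the period, a maximal family $t_1<\dots<t_n$ of such points with mutual distances at least 1. Then $t_{j+1}-t_j=2+o(1)$ uniformly in $j$. Since $\ve=(\frac{4\sqrt3}5+o(1))M$, the angles $\theta_j=\ve t_j$ have the stated spacing. By \eqref{HX}, if $t_j$ is the point of the family nearest to $t$, then
\begin{equation}\label{shape}
H(z,\ve t)=1-z+\ve^2X_*\Big(\frac{5z}{4M},\,t-t_j\Big)+o(M^2)
\end{equation}
uniformly in $z$ and $t$.

Now consider the convex hull in claim (b). The support function of its section in the direction $\theta=\ve t$ is the least concave majorant, in $z$, of $r(z)\cos(\theta-\theta_j)$ that equals 1 at $z=0$. Since $h(y)=\frac{48}{25}X_*(\frac54y,0)$,
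$$
r(z)\cos(\theta-\theta_j)=1-z+\ve^2\Big[X_*\Big(\frac{5z}{4M},0\Big)-\frac{(t-t_j)^2}2\Big]+o(M^2).
$$
By $(*)$, this majorant is also given by the right side of \eqref{shape}. The Hausdorff distance between two convex sets is the uniform distance between their support functions, so claim (b) is proved.

\end{document}
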